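# The optimal tower height in the effective difference Nullstellensatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ovchinnikov, Pogudin and Scanlon bounded the number of shifts needed to test a system of algebraic difference equations for consistency, or to eliminate unknowns from it. For a system of dimension $d\ge1$ and degree $D$, their bound is a tower of exponentials of height $d-1$. We reduce the height to $\lfloor d/2\rfloor$ and prove that this is optimal. For $D\ge 22$ we determine the top of the tower up to an absolute constant factor: it is $\Theta(D)$ for even $d$ and $\Theta(D^3)$ for odd $d$. We also prove that the consistency problem is TOWER-complete, so no algorithm solves it in elementary time.

## 1. Introduction

Let $(\Bbbk,\sigma)$ be a difference field of any characteristic, and let $F\subset \Bbbk\{u_1,\dots,u_r\}$ be a finite set of difference polynomials. Put
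$$I_\ell(F)=\langle \sigma^i(F):0\le i<\ell\rangle .$$
The system $F=0$ is *consistent* if it has a solution in a difference ring containing $\Bbbk$. Equivalently, $1\notin I_\ell(F)$ for every $\ell$. For constant complex coefficients, this is equivalent to solvability in complex sequences [OPS, Theorem 7.1]. If $F$ is inconsistent, let
$$N(F)=\min\{\ell:1\in I_\ell(F)\}.$$

Discard unknowns that do not occur, and let $h_i$ be the order of $F$ in $u_i$. As ordinary polynomials in the $H=\sum_i(h_i+1)$ variables $\sigma^j(u_i)$, $0\le j\le h_i$, the elements of $F$ define a variety $X\subset\mathbb A^H$. Its *degree* is the sum of the degrees of all its geometric irreducible components. Let
$$\pi_1,\pi_2:\mathbb A^H\to\mathbb A^n,\qquad n=h_1+\dots+h_r,$$
be the projections that forget the coordinates $\sigma^{h_i}(u_i)$ and the coordinates $u_i$, respectively.

The best possible bound in the effective difference Nullstellensatz is
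$$B^*(d,D)=\sup\{N(F): F\text{ inconsistent},\ \dim X\le d,\ \deg X\le D\},$$
where the field and the number of unknowns are arbitrary. Write $\exp_0(x)=x$ and $\exp_{k+1}(x)=2^{\exp_k(x)}$, and set
$$\beta(E)=\binom{E+2}{3}+E+1=\frac{E^3}{6}+\frac{E^2}{2}+\frac{4E}{3}+1 .$$

### Previous results

Ovchinnikov, Pogudin and Scanlon [OPS, Theorems 3.1 and 3.4] proved that $B^*(d,D)\le B(d,D)$, and that the same bound works for elimination, where
$$B(0,D)=D+1,\qquad B(1,D)=\beta(D),\qquad B(d+1,D)=B(d,D)+D^{B(d,D)}\quad(d\ge1).$$
For $d\ge1$ and $D\ge2$ this exceeds $\exp_{d-1}(D^3/6)$. They showed that the bound is sharp for $d=0$ and for $(d,D)=(1,2)$.

Later work gave computable bounds for differential-difference equations [LOPS1, LOPS2]. It also showed that several related problems, such as radical ideal membership and solvability in real sequences, are undecidable [PSW]. To my knowledge, $B(d,D)$ has remained the best upper bound, and no tower lower bound was known.

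### New results

**Theorem A.** *For all $k\ge0$ and $D\ge22$,*
$$\exp_k(D/10)\ \le\ B^*(2k,D)\ \le\ \exp_k(7D),$$
$$\exp_k\big((D/16)^3\big)\ \le\ B^*(2k+1,D)\ \le\ \exp_k(5D^3).$$
*The upper bounds hold for all $D\ge2$. The lower bounds hold already for first-order systems with constant coefficients over $\mathbb Q$, or over any field that is not algebraic over a finite field.*

The upper bounds follow from a more precise statement. For $D\ge 2$ define
$$
\begin{aligned}
U(0,D)&=D+1, & U(2,D)&=(D+1)\,\beta\big(1+(D-1)2^{D}\big),\\
U(1,D)&=\beta(D), & U(3,D)&=\beta(D)\,\beta\big(1+(D-1)2^{D^3+D}\big),
\end{aligned}
$$
$$U(d+2,D)=U(d,D)\,\beta\big(D^{U(d,D)}\big)\qquad(d\ge2).$$

**Theorem B.** *Let $d\ge0$ and $D\ge2$.*

1. *Suppose that $\dim\overline{\pi_1(X)}\le d$ and $\deg X\le D$. Then $F$ is consistent if and only if $1\notin I_{U(d,D)}(F)$.*
2. *Let $F\subset\Bbbk\{\mathbf x,\mathbf u\}$ be finite, and suppose that it satisfies these hypotheses as a system in $\mathbf u$ over $\operatorname{Frac}\Bbbk\{\mathbf x\}$. Then the difference ideal generated by $F$ contains a nonzero element of $\Bbbk\{\mathbf x\}$ if and only if $I_{U(d,D)}(F)$ does.*
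3. *If $d\ge2$, then $U(d,D)<B(d,D)$.*

The dimension hypothesis here is weaker than the hypothesis $\dim X\le d$ of [OPS]. In particular, one may always take $d=h_1+\dots+h_r$. Here are some values of the two bounds.

| $(d,D)$ | $B(d,D)$ | $U(d,D)$ |
|---|---|---|
| $(2,2)$ | $135$ | $123$ |
| $(2,3)$ | $4\,782\,983$ | $3\,948$ |
| $(2,4)$ | $>10^{15}$ | $104\,375$ |
| $(3,2)$ | $>10^{40}$ | $<1.3\cdot10^9$ |

The tower cannot be avoided by using a different algorithm. Recall that TOWER is the class of languages decidable in time $\exp_{p(|w|)}(1)$ on input $w$, for some elementary function $p$. Completeness refers to elementary many-one reductions, and a TOWER-complete problem is not decidable in elementary time [Sch].

**Theorem C.** *Deciding whether a finite system of difference equations with integer coefficients has a solution in complex sequences is TOWER-complete. This remains true for equations of order at most one and degree at most two.*

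### Methods

We use three ideas from [OPS, §6.2]: trains, the fact that a repetition in a train forces consistency, and the counting argument behind the cubic bound for $d=1$. Our new step applies that argument to whole blocks of a train. The induction then gains two dimensions for each exponential.

The lower bound nests counters, as is traditional in non-elementary lower bounds [St]. Programs were encoded by difference equations in [PSW]. Our counters must meet three further requirements: they terminate from every initial point over the algebraic closure, each exponential costs only two dimensions, and the degree is bounded independently of the number of counters.

We use the following standard properties of degree [He]:
$$\deg(V\cap W)\le\deg V\deg W,\qquad \deg(V\times W)=\deg V\deg W,\qquad \deg(V\cup W)\le\deg V+\deg W.$$
Affine subspaces have degree one, and $V$ has at most $\deg V$ irreducible components.

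## 2. The upper bound

Throughout §§2.1–2.3, $F$ is inconsistent, $\dim\overline{\pi_1(X)}\le d$ and $\deg X\le D$. We assume $X\ne\varnothing$, since otherwise $N(F)=1$.

### 2.1. Trains and their states

Embed $\Bbbk$ in an algebraically closed difference field $K$ on which $\sigma$ is bijective. For example, take the inversive closure of $\Bbbk$ and extend $\sigma$ to its algebraic closure. All varieties are taken over $K$. Applied coordinatewise, $\sigma$ is a Zariski homeomorphism that preserves dimension and degree and commutes with coordinate projections.

The variety of partial solutions of length $\ell$ is
$$P_\ell=\{(p_1,\dots,p_\ell):\ p_i\in\sigma^{i-1}X\ \ (i\le \ell),\quad \pi_2(p_i)=\pi_1(p_{i+1})\ \ (i<\ell)\}.$$
After identifying the repeated coordinates, it is the zero set of $F,\sigma F,\dots,\sigma^{\ell-1}F$. By Hilbert's Nullstellensatz,
$$P_\ell=\varnothing\iff 1\in I_\ell(F).\tag{1}$$

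A *train* of length $\ell$ is a nonempty irreducible closed subset $Z\subset P_\ell$. (In [OPS] the word denotes the sequence of closures of its projections.) Its *states* and its *rank* are
$$s_i(Z)=\sigma^{1-i}\big(\overline{\pi_1(\mathrm{pr}_iZ)}\big)\quad(1\le i\le\ell),\qquad \operatorname{rk}Z=\min_i\dim s_i(Z).$$
The states are irreducible closed subsets of $\overline{\pi_1(X)}$. If $Z\subset Z'$ are trains, then $s_i(Z)\subset s_i(Z')$.

For an interval $J=[a,b]\subset[1,\ell]$, the restriction
$$Z_J=\sigma^{1-a}\big(\overline{\mathrm{pr}_JZ}\big)$$
is a train of length $|J|$ with states $s_a(Z),\dots,s_b(Z)$.

For irreducible closed sets $S,S'\subset\mathbb A^n$, write $S\to S'$ if there is an irreducible closed $Y\subset X$ with
$$\overline{\pi_1(Y)}=S,\qquad \overline{\pi_2(Y)}=\sigma S'.$$
Let $\prec$ be the transitive closure of $\to$.

**Lemma 1.** *The relation $\prec$ is a strict partial order. Every train satisfies $s_1(Z)\prec\dots\prec s_\ell(Z)$. In particular, its states are pairwise distinct.*

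*Proof.* The variety $Y=Z_{\{i\}}$ witnesses $s_i(Z)\to s_{i+1}(Z)$. It remains to exclude $S\prec S$.

Repeating such a cycle gives irreducible closed sets $Y_1,Y_2,\ldots\subset X$ with $\overline{\pi_2(Y_i)}=\sigma\,\overline{\pi_1(Y_{i+1})}$. Let $\Omega$ be an algebraically closed extension of $K$ of infinite transcendence degree. We choose inductively points $p_i\in\Omega^H$, generic in $\sigma^{i-1}Y_i$ over $K$, with $\pi_2(p_i)=\pi_1(p_{i+1})$.

Given $p_i$, take any generic point $p$ of $\sigma^iY_{i+1}$. Then $\pi_1(p)$ and $\pi_2(p_i)$ are generic points of the same variety, so some $K$-automorphism of $\Omega$ sends the first to the second. Let $p_{i+1}$ be the image of $p$.

Thus every $P_\ell$ has an $\Omega$-point. This contradicts the inconsistency of $F$. ∎

### 2.2. Counting blocks

**Lemma 2.** *Let $e\ge0$. Consider finitely many trains, of arbitrary lengths, each of rank at most $e+1$. They can be numbered $W_1,\dots,W_\tau$ so that the following holds, with $\delta_i=\deg W_i$ and $E=\sum_i\delta_i$.*

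*Let $Z$ be any train of rank at least $e$. Let $J_1,\dots,J_\nu$ be intervals of its positions, each beginning immediately after the preceding one, and suppose that $Z_{J_\mu}\subset W_{i_\mu}$ for each $\mu$. Then:*

*(a) for $j\le i$, at most $\delta_i\delta_j$ indices $\mu$ satisfy $(i_\mu,i_{\mu+1})=(i,j)$;*

*(b) $\nu<\beta(E)$.*

*Proof.* In each $W_i$ choose a position $a_i$ whose state $S_i=s_{a_i}(W_i)$ has dimension at most $e+1$. By Lemma 1, we can number the trains so that
$$S_i\prec S_j\ \Longrightarrow\ i<j.\tag{2}$$

(a) Fix $j\le i$, and let $l,l'$ be the lengths of $W_i,W_j$. The variety
$$Q=(W_i\times\sigma^{l}W_j)\cap P_{l+l'}$$
is cut out of the product by the linear equations $\pi_2(p_l)=\pi_1(p_{l+1})$. It therefore has at most $\delta_i\delta_j$ irreducible components. If $(i_\mu,i_{\mu+1})=(i,j)$, then $Z_{J_\mu\cup J_{\mu+1}}$ lies in one of them. It suffices to show that each component $C$ arises in this way for at most one $\mu$.

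The component $C$ is a train, and
$$s_{a_i}(C)\subset S_i,\qquad s_{l+a_j}(C)\subset S_j,\qquad s_{a_i}(C)\prec s_{l+a_j}(C).$$
By (2), the two inclusions cannot both be equalities. Since $S_i$ and $S_j$ are irreducible of dimension at most $e+1$, there is a position $a$, depending only on $C$, with $\dim s_a(C)\le e$.

Suppose $Z_{J_\mu\cup J_{\mu+1}}\subset C$. The state of $Z$ at position $\min J_\mu+a-1$ has dimension at least $e$ and lies in the irreducible variety $s_a(C)$. Hence it equals $s_a(C)$. The states of $Z$ are distinct, so this determines $\mu$.

(b) If $i_{\mu+1}>i_\mu$, then $1\le i_{\mu+1}-i_\mu$. Otherwise write $1=(i_{\mu+1}-i_\mu)+(i_\mu-i_{\mu+1}+1)$. Summing over $\mu$ and using (a) gives
$$\nu-1\le \tau-1+\sum_{j\le i}(i-j+1)\,\delta_i\delta_j .$$

Partition $\{1,\dots,E\}$ into consecutive intervals $A_1,\dots,A_\tau$ of sizes $\delta_1,\dots,\delta_\tau$. If $j<i$, $a\in A_i$ and $b\in A_j$, then $a-b+1\ge i-j+1$. The sum of $a-b+1$ over the pairs $b\le a$ within $A_i$ is at least $\delta_i+2\binom{\delta_i}2=\delta_i^2$. Hence
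$$\sum_{j\le i}(i-j+1)\,\delta_i\delta_j\le\sum_{1\le b\le a\le E}(a-b+1)=\binom{E+2}3 .$$
Since $\tau\le E$, we obtain $\nu\le\beta(E)-1$. ∎

### 2.3. Two dimensions for each exponential

Let $X_1,\dots,X_c$ be the irreducible components of $X$, with degrees $D_1,\dots,D_c$. For a word $w=w_1\cdots w_\ell$ over $\{1,\dots,c\}$, put
$$P_w=P_\ell\cap\prod_{i=1}^{\ell}\sigma^{i-1}X_{w_i},\qquad \operatorname{wt}(w)=\prod_{i=1}^{\ell} D_{w_i}.$$
As $P_w$ is a linear section of the product, $\deg P_w\le\operatorname{wt}(w)$. The empty word has weight $1$, and the weight of a set of words is the sum of their weights. Every train lies in some $P_w$, and we call such a word $w$ a *signature* of the train.

Let $\Sigma_e$ consist of the empty word and all signatures of trains of rank at least $e$. This set is closed under taking prefixes. When it is finite, define:

- $\ell_e$ to be one more than the greatest length of a word in $\Sigma_e$;
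- $\partial\Sigma_e$ to be the set of words outside $\Sigma_e$ whose proper prefixes all lie in $\Sigma_e$;
- $E_e=\operatorname{wt}(\partial\Sigma_e)$.

By (1), $N(F)=\ell_0$.

The one-letter extensions of words in $\Sigma_e$ are exactly the nonempty words in $\Sigma_e$ together with the words in $\partial\Sigma_e$. Comparing weights gives
$$E_e=1+(\deg X-1)\operatorname{wt}(\Sigma_e)\le D^{\ell_e},\tag{3}$$
where the inequality uses $\operatorname{wt}(\Sigma_e)\le\sum_{i<\ell_e}(\deg X)^i$.

**Proposition 3.** *If $e\ge0$ and $\Sigma_{e+2}$ is finite, then $\Sigma_e$ is finite and*
$$\ell_e\le\ell_{e+2}\,\beta(E_{e+2}).$$

*Proof.* Let $W_1,\dots,W_\tau$ be the irreducible components of the varieties $P_w$ with $w\in\partial\Sigma_{e+2}$. Their degrees sum to at most $E_{e+2}$. Each has rank at most $e+1$, because it has a signature outside $\Sigma_{e+2}$.

Put $\nu=\beta(E_{e+2})$, and suppose that $Z$ is a train of rank at least $e$ and length $\ell_{e+2}\nu$. Every word of length at least $\ell_{e+2}$ has a nonempty prefix in $\partial\Sigma_{e+2}$ of length at most $\ell_{e+2}$. So a signature of $Z$ begins with a concatenation of $\nu$ words from $\partial\Sigma_{e+2}$.

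Let $J_1,\dots,J_\nu$ be the intervals occupied by these words. Each $Z_{J_\mu}$ is irreducible, so it lies in some $W_i$. This contradicts Lemma 2(b). ∎

We start the induction with direct estimates of the weights. These avoid a factor $\log D$ at the top of the tower.

**Lemma 4.** *We have $\ell_d\le D+1$ and $\operatorname{wt}(\Sigma_d)\le2^D$. If $d\ge1$, then $\ell_{d-1}\le\beta(D)$ and $\operatorname{wt}(\Sigma_{d-1})\le2^{D^3+D}$.*

*Proof.* For any numbering of the components, the strictly increasing words, including the empty word, have total weight $\prod_i(1+D_i)\le2^D$.

Number the components so that $\overline{\pi_1(X_i)}\prec\overline{\pi_1(X_j)}$ implies $i<j$. If $Z$ has rank at least $d$ and signature $w$, then $s_a(Z)=\overline{\pi_1(X_{w_a})}$ for every $a$, by dimension. Lemma 1 shows that $w$ is strictly increasing. This proves the first assertion.

For the second, apply Lemma 2 with $e=d-1$ to the length-one trains $X_i$, numbered as in that lemma, and to singleton intervals. Part (b) gives $\ell_{d-1}\le\beta(D)$. By part (a), a word $w\in\Sigma_{d-1}$ has at most $\sum_{j\le i}D_iD_j\le D^2$ positions with $w_{a+1}\le w_a$. It is therefore a concatenation of $D^2+1$ strictly increasing words, some possibly empty. Hence $\operatorname{wt}(\Sigma_{d-1})\le(2^D)^{D^2+1}$. ∎

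### 2.4. Proof of Theorem B and of the upper bounds in Theorem A

Suppose $F$ is inconsistent. We claim that $\ell_{d-j}\le U(j,D)$ for $0\le j\le d$. For $j=0,1$ this is Lemma 4. For $j=2,3$ it follows from Proposition 3, Lemma 4 and the equality in (3). For $j\ge4$ it follows by induction from Proposition 3 and the inequality in (3). Taking $j=d$ gives $N(F)\le U(d,D)$, which proves part 1.

For part 2, clearing denominators shows that $I_\ell(F)\cap\Bbbk\{\mathbf x\}\ne0$ if and only if $I_\ell(F)$ becomes the unit ideal over $\operatorname{Frac}\Bbbk\{\mathbf x\}$. Apply part 1 over that difference field.

Next we estimate $U$. Put $V_d=4D\,U(d,D)$. Since $\beta(E)\le E^3$ for $E\ge2$, we have, for $D\ge2$,
$$V_2\le4D^4(D+1)2^{3D}\le2^{7D},\qquad V_3\le4D^72^{3D^3+3D}\le2^{5D^3}.$$
For $d\ge2$, put $u=U(d,D)$. Using $D\le2^{D-1}$,
$$V_{d+2}\le4Du\,D^{3u}\le4\cdot2^{Du}\,2^{3(D-1)u}\le2^{4Du}=2^{V_d}.$$
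Together with the immediate cases $d=0,1$, this gives
$$U(2k,D)\le\exp_k(7D),\qquad U(2k+1,D)\le\exp_k(5D^3).\tag{4}$$
These are the upper bounds in Theorem A.

For part 3, note that $B(2,D)>D^7>5D^3$. Thus for $d\ge3$,
$$B(d,D)>\exp_{d-2}(5D^3)\ge\exp_{\lfloor d/2\rfloor}(5D^3)\ge U(d,D).$$
For $d=2$ and $D\ge4$, we have $B(2,D)>4^{\beta(D)}\ge2^{7D}\ge U(2,D)$. The two remaining cases are in the table in §1. ∎

## 3. The lower bound

Let $\Bbbk$ be a field containing a nonzero element $g$ of infinite multiplicative order, for example $\Bbbk=\mathbb Q$ and $g=2$. Let $K=\overline{\Bbbk}$, with $\sigma$ acting as the identity.

A *path of length $\ell$* in a binary relation is a sequence of $\ell+1$ points in which each point is related to the next. Paths are taken over $K$, and primes denote the next values of variables. By (1), a first-order system whose paths have bounded length is inconsistent, and $N(F)$ exceeds the length of each of its paths.

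### 3.1. Dimensions zero and one

A *seed of length $L\ge1$* is a closed relation $\Gamma\subset\mathbb A^2\times\mathbb A^2$ defined over $\Bbbk$, together with points $\alpha,\omega\in\Bbbk^2$, such that:

- the paths in $\Gamma$ have bounded length;
- some path of length exactly $L$ leads from $\alpha$ to $\omega$.

The $L$ points $\big((g^{i-1},0),(g^i,0)\big)$, $1\le i\le L$, form a seed of dimension $0$, degree $L$ and length $L$.

**Lemma 5.** *For every $m\ge2$ there is a seed of dimension $1$, degree $2m-1$ and length $m^3-1$.*

*Proof.* Parametrize $m$ vertical and $m$ horizontal lines in the plane by
$$\gamma_j(\theta)=(g^j,\ g^{-j}\theta),\qquad\gamma_{m+i}(\theta)=(g^{-mi}\theta,\ g^{mi})\qquad(0\le i,j<m).$$
Let $\Lambda_a$ be the image of $\gamma_a$. On every line, $\theta$ is the product of the two coordinates. The intersection points of distinct lines are
$$G_e=\gamma_j(g^e)=\gamma_{m+i}(g^e),\qquad e=j+mi\in\{0,\dots,m^2-1\}.$$

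Put $c_{m-1}=g$, and $c_a=1$ for $a\ne m-1$. Let $\Gamma$ be the union of the $2m-1$ lines
$$\Gamma_a=\{(\gamma_a(\theta),\gamma_{a+1}(c_a\theta)):\theta\in K\},\qquad0\le a\le2m-2 .$$

*Paths have bounded length.* Given a path $v_0,\dots,v_\ell$, choose $a_\mu$ with $(v_{\mu-1},v_\mu)\in\Gamma_{a_\mu}$. Call $\mu\in[1,\ell-1]$ a *jump* if $a_{\mu+1}\ne a_\mu+1$. At a jump, $v_\mu$ lies on the distinct lines $\Lambda_{a_\mu+1}$ and $\Lambda_{a_{\mu+1}}$, so $v_\mu=G_e$ for some $e$.

Each step multiplies $\theta$ by $1$ or $g$, so $e$ does not decrease from one jump to the next. Suppose that consecutive jumps $\mu<\mu'$ have the same $e$. Then no step between them has label $m-1$. It follows that $\Lambda_{a_{\mu+1}}$ and $\Lambda_{a_{\mu'}+1}$ are distinct parallel lines. Both contain $G_e$, which is impossible. So there are at most $m^2$ jumps, and $\ell\le(m^2+1)(2m-1)$.

*A long path.* For $0\le e\le m^2-2$, start at $G_e$ on the line $\Lambda_{e\bmod m}$ and follow the lines in order as far as $\Lambda_{m+\lfloor(e+1)/m\rfloor}$. This path ends at $G_{e+1}$. Concatenating these paths gives a path from $\alpha=G_0$ to $\omega=G_{m^2-1}$ of length
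$$\sum_{e=0}^{m^2-2}\Big(m+\Big\lfloor\frac{e+1}m\Big\rfloor-(e\bmod m)\Big)=m^3-1 .\qquad∎$$

Taking $m=\lceil D/2\rceil$ gives $B^*(1,D)\ge D^3/8$ for $D\ge3$. Thus the bound $\beta(D)\sim D^3/6$ of [OPS] is asymptotically within a factor $4/3$ of the truth.

### 3.2. A stack of counters

**Proposition 6.** *Suppose there is a seed of dimension $\varepsilon$, degree $\Delta$ and length $L$. For every $k\ge1$ there is an inconsistent first-order system $F$ over $\Bbbk$, in $2k+4$ unknowns, with*
$$\dim X\le2k+\varepsilon,\qquad\deg X\le4\Delta+10,\qquad N(F)>\exp_k(L).$$

The basic operation is to *append a bit* $b\in\{0,1\}$ to a variable $t$, which means replacing $t$ by $g^bt^2$. Starting from $t=1$ and appending $M$ bits produces exactly the values $g^e$ with $0\le e<2^M$.

A counter is a pair $(x,t)$. We allow $x$ to be multiplied by $g$ only after its value has been rebuilt in $t$. The bits for rebuilding are supplied by the increments of the preceding counter. We keep the counters on a stack, so that the same few rules operate all of them.

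*Proof.* **Construction.** A *configuration* consists of a mode $q\in\{0,1,g\}$, a point $v\in\mathbb A^2$, and a tuple $R=(R_1,\dots,R_k)$ of pairs $R_i=(x_i,t_i)\in\mathbb A^2$. There is one more unknown $z$, of order zero, which is used to express non-vanishing.

A step follows one of the six rules below. Coordinates with no specified effect stay unchanged, and $z=0$ in rules that do not mention $z$. Where a bit $b$ occurs, both values are allowed. If $k=1$, omit the update of $t_2$.

| Rule | $q\to q'$ | Condition | Effect | Degree at most |
|---|---|---|---|---|
| run | $0\to0$ | none | $(v,v')\in\Gamma,\ \ t_1'=g^bt_1^2$ | $4\Delta$ |
| stop | $0\to1$ | $v=\omega$ | $v'=\alpha$ | $1$ |
| pop | $1\to1$ | $v=\alpha,\ zx_1=1$ | $R'=(R_2,\dots,R_k,(0,1))$ | $2$ |
| tick | $1\to g$ | $v=\alpha,\ t_1=x_1$ | $R_1'=(gx_1,1),\ \ t_2'=g^bt_2^2$ | $4$ |
| push | $g\to g$ | $v=\alpha,\ x_k=0$ | $R'=((1,1),R_1,\dots,R_{k-1})$ | $1$ |
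| resume | $g\to0$ | $v=\alpha,\ zx_k=1$ | none | $2$ |

Each rule defines a closed set in the space with coordinates $(q,v,R,q',v',R',z)$. For a fixed $b$, a rule consists of affine-linear equations, at most one quadratic equation and, for *run*, the condition $(v,v')\in\Gamma$. This gives the listed degree bounds. The *run* rule has dimension $2k+\varepsilon$, and the others have dimension at most $2k$.

Let $X$ be the union of these sets, and let $F$ be a finite set of equations for $X$ over $\Bbbk$. The projection of $X$ to $(q,v,R)$ has finite fibres. Hence $z$ and every primed variable occur in $F$, and $X$ is the variety associated with $F$ in §1. It satisfies the stated dimension and degree bounds.

**Rounds.** Let $M_0$ bound the lengths of paths in $\Gamma$. There are at most $M_0$ consecutive *run* steps. There are at most $k$ consecutive *pop* steps, because after $k$ of them $x_1=0$. There are at most $k$ consecutive *push* steps, because after $k$ of them $x_k=1$. The modes force the cyclic pattern
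$$\text{run}^*\ \ \text{stop}\ \ \text{pop}^*\ \ \text{tick}\ \ \text{push}^*\ \ \text{resume}.$$
Therefore
$$\text{any }M_0+2k+3\text{ consecutive steps include a resume step.}\tag{5}$$

Call a configuration *ready* if $q=0$, $v=\alpha$ and $x_k\ne0$. Every *resume* step ends in a ready configuration. A *round* is a path that starts at a ready configuration and ends with its first *resume* step.

A round cannot contain $k$ pops, since then $R_1=(0,1)$ and *tick* is impossible. So it contains $j-1$ pops for some $j\in\{1,\dots,k\}$. We call $j$ its *level*.

After the tick, the $x$-coordinate in position $k-j+1$ is the original $x_k$ or $gx_k$, and so is nonzero. All later $x$-coordinates are zero. Since *push* requires the last $x$-coordinate to be zero and *resume* requires it to be nonzero, exactly $j-1$ pushes follow. They discard all the pairs inserted by the pops.

Consequently, in terms of the original positions, the rounds of level $j$ are exactly the following operations.

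1. Follow a path in $\Gamma$ from $\alpha$ to $\omega$, appending an arbitrary bit to $t_1$ at each step.
2. Require $x_1\cdots x_{j-1}\ne0$ and $t_j=x_j$.
3. Reset $R_1,\dots,R_{j-1}$ to $(1,1)$ and replace $R_j$ by $(gx_j,1)$. If $j<k$, append an arbitrary bit to $t_{j+1}$.

**All paths have bounded length.** Put $M_j=2^{M_{j-1}}+1$ for $j\ge1$. We prove by induction on $j$:

> A sequence of consecutive rounds, all of level at most $j$, contains at most $M_j$ rounds of level $j$.

After a round of level $j$ we have $t_j=1$. Until the test in the next round of level $j$, the variable $x_j$ is unchanged, and $t_j$ changes only by the appending of at most $M_{j-1}$ bits. For $j=1$, these bits come from one path in $\Gamma$. For $j>1$, they come from the intervening rounds of level $j-1$, whose number is bounded by the induction hypothesis.

Thus in every round of level $j$ except possibly the first, the tested value of $x_j$ lies in
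$$\{g^e:0\le e<2^{M_{j-1}}\}.$$
Each of these tested values is $g$ times the preceding one, so they are distinct. This proves the claim.

It follows that any sequence of consecutive rounds has fewer than $\prod_{j=1}^k(M_j+1)$ members. By (5), the lengths of all paths are bounded, whatever their initial configuration. Hence $F$ is inconsistent.

**A long path.** Put $L_j=\exp_j(L)$. We prove by induction on $j\ge1$:

> Start at a ready configuration with all $x_i\ne0$ and $R_1=\dots=R_j=(1,1)$. Then there is a sequence of rounds of level at most $j$ containing exactly $L_j$ rounds of level $j$. If $j<k$, the bits appended to $t_{j+1}$ can be prescribed arbitrarily.

Rounds keep all the $x_i$ nonzero, so only the tests $t_j=x_j$ need attention. We perform one round of level $j$ for each $e=0,\dots,L_j-1$. At the start of stage $e$ we will have $R_j=(g^e,1)$ and $R_i=(1,1)$ for $i<j$. Write $e$ in binary with exactly $L_{j-1}$ digits.

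If $j=1$, append these digits to $t_1$ along the seed's path of length $L_0$, and complete a round of level $1$. If $j>1$, use the induction hypothesis to append them to $t_j$, and then perform a round of level $j$.

In both cases the test succeeds, because $t_j=g^e=x_j$. The bit appended to $t_{j+1}$ is arbitrary, and the round establishes the starting conditions for stage $e+1$. This proves the claim.

Taking $j=k$ gives a path of length at least $L_k$. Thus $N(F)>\exp_k(L)$. ∎

### 3.3. Proof of the lower bounds in Theorem A

Let $D\ge22$. For $k=0$, the seeds themselves give $B^*(0,D)\ge D+1$ and $B^*(1,D)\ge D^3/8$. Now let $k\ge1$.

For dimension $2k$, apply Proposition 6 to the zero-dimensional seed with
$$\Delta=L=\Big\lfloor\frac{D-10}4\Big\rfloor\ge\frac{D-13}4\ge\frac D{10}.$$

For dimension $2k+1$, use the seed of Lemma 5 with $m=\lfloor(D-6)/8\rfloor\ge2$. Then $4\Delta+10=8m+6\le D$, while $D\le8m+13\le15m$. Hence
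$$L=m^3-1\ge\frac78\Big(\frac D{15}\Big)^3\ge\Big(\frac D{16}\Big)^3 .$$
This completes the proof of Theorem A. ∎

The same lower bounds apply to elimination. Indeed, if $F$ does not involve $\mathbf x$, then $I_\ell(F)\cap\Bbbk\{\mathbf x\}\ne0$ exactly when $1\in I_\ell(F)$.

## 4. Proof of Theorem C

**Membership.** This direction also follows from the bound in [OPS]. The number $H$ and, by Bézout's inequality, the degree of $X$ are bounded by elementary functions of the input size. By Theorem B and (4), it suffices to test the consistency of an ordinary polynomial system whose size is at most a tower of elementary height. That test takes time elementary in the size of the polynomial system [He]. So the problem belongs to TOWER.

**Hardness.** Let $\mathcal L$ be a language in TOWER. Deterministic counter machines, with increments, zero tests and decrements of nonzero counters, simulate Turing machines with elementary overhead [Mi]. Hence there is such a machine with the following property. From an input $w$ one can compute, in elementary time, an initial configuration $c_w$ and an integer $k\ge1$ in unary such that:

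- if $w\in\mathcal L$, the machine reaches its accepting instruction from $c_w$ within $\exp_k(1)$ moves;
- if $w\notin\mathcal L$, it never does.

Represent a machine configuration by the vector $c$ consisting of its instruction number and counter values. Each possible move is a conjunction of equations of degree at most two in $c$, $c'$ and an auxiliary unknown $\zeta$. The test that a counter $c_i$ is nonzero is written $\zeta c_i=1$. In characteristic zero, the paths of this relation that start at $c_w$ are exactly the initial segments of the machine's computation.

Call the system of Proposition 6 with $g=2$ and the one-point seed the *clock*. Its paths have bounded length, and one has length at least $\exp_k(1)$. Its transition relation is a disjunction of at most eight conjunctions of integer equations of degree at most two.

Now allow two kinds of combined step:

- an *ordinary step*, in which the machine and the clock each make one move;
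- a *restart*, which requires that the machine is at its accepting instruction, sets $c'=c_w$, and places no condition on the clock.

The combined relation has the form $\bigvee_a\bigwedge_b(f_{ab}=0)$ with $\deg f_{ab}\le2$. Using new unknowns $\lambda_a,y_{ab}$ of order zero, express it by the equations
$$\sum_a\lambda_a=1,\qquad y_{ab}=f_{ab},\qquad\lambda_ay_{ab}=0 .$$
This is a system $F_w$ of order at most one and degree at most two, computable from $w$ in elementary time.

If $w\in\mathcal L$, run the machine alongside a sufficiently long clock path until it accepts, restart, and repeat. This gives a periodic sequence solution of $F_w$.

Conversely, suppose $F_w$ has a solution in complex sequences. By (1), it has arbitrarily long paths over $\overline{\mathbb Q}$. The clock bounds the number of consecutive ordinary steps, so some path contains two restarts. Between consecutive restarts, the machine runs from $c_w$ to its accepting instruction. Hence $w\in\mathcal L$. ∎
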